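\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Ot}{\widetilde{O}}

\title{\bf Fully Dynamic Shortest Paths in Planar Graphs in $n^{3/5+o(1)}$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study exact distance queries in a directed planar graph whose real arc lengths change online. Since the work of Fakcharoenphol and Rao in 2001, the best bound for this problem has been $n^{2/3}$ per operation, up to logarithmic factors. First, we show that the distances between the border vertices of a planar cluster of size $r$ can be maintained in $r^{3/4+o(1)}$ amortized time per update, although a single update may change $\Theta(r)$ of them. Second, we derive a randomized data structure that supports arbitrary length changes and exact distance queries in $n^{3/5+o(1)}$ amortized time. Third, we obtain the same bound for dynamic minimum cuts and maximum flows in directed planar graphs, for query vertices on a common face.
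\end{abstract}

\section{Introduction}

Cuts, flows and shortest paths in planar graphs are tied together by duality~\cite{hassin}, and the fastest algorithms for all three share one tool. The graph is divided into clusters of size $r$ with $O(\sqrt r\,)$ border vertices each, and every cluster is replaced by its \emph{dense distance graph}, the table of distances between its border vertices. Fakcharoenphol and Rao~\cite{fr} showed how to run Dijkstra's algorithm on these tables in $\Ot(n/\sqrt r\,)$ time. (The notation $\Ot$ hides factors polylogarithmic in $n$.) A length change is handled by recomputing one table in $\Ot(r)$ time, and balancing the two costs gives $\Ot(n^{2/3})$ per operation.

Italiano and Sankowski~\cite{is} used this scheme to obtain $O(n^{2/3}\log^2 n)$ time for dynamic shortest paths, and $O(n^{2/3}\log^3 n)$ time for dynamic minimum cuts in undirected planar graphs; see also~\cite{insw}. Other work improved the lower-order factors~\cite{klein,kmns,gk}, but not the exponent. Abboud and Dahlgaard~\cite{ad} proved a conditional lower bound of $n^{1/2-o(1)}$, which already holds for length changes in a fixed graph. Das, Probst Gutenberg and Wulff-Nilsen~\cite{dpw} matched it when all updates are known in advance, and when lengths only decrease. Very recently, Karczmarz and W{\l}odarczyk~\cite{kw} obtained $O(n^{0.664})$ time for online planar \emph{reachability} under edge insertions and deletions. For online exact distances, the best published exponent that we know of is still $2/3$.

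Our main contribution is a polynomial improvement of this bound.

\begin{theorem}\label{thm:main}
Let $G$ be a directed planar graph with $n$ vertices and arc lengths in $\mathbb R_{\ge0}\cup\{\infty\}$, and let $1\le r\le n$. After $n^{1+o(1)}r^{1/4}$ preprocessing time, one can change the length of any arc in $r^{3/4}n^{o(1)}$ amortized time, and report the distance between any two vertices in $\Ot(n/\sqrt r\,)$ time. For $r=n^{4/5}$, both operations take $n^{3/5+o(1)}$ time.
\end{theorem}

The algorithm only adds, subtracts and compares lengths. It is randomized. On any polynomially long sequence of operations, even one that depends on earlier answers, the answers and the time bounds hold with high probability. The choice $r=n$ gives $\Ot(\sqrt n\,)$ query time with $n^{3/4+o(1)}$ update time. As a second contribution, we get $n^{3/5+o(1)}$ time for capacity changes and for max-flow queries between vertices on a common face (Corollary~\ref{cor:flow}).

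The result has three limitations. It does not reach the exponent $1/2$. Arcs can be removed and restored, as in~\cite{fr,ad}, but new edges cannot be added, as they can in~\cite{is}. Finally, we do not obtain cut queries between arbitrary pairs of vertices.

The improvement comes from not recomputing tables. Deleting an arc $e$ may change most entries of a table, but wherever all the paths used $e$, the old entries had a trivial structure. So a deletion destroys little nontrivial structure, and little can be created on average. Two obstacles stand between this observation and an algorithm. A shortest path may cross the boundary between two clusters many times. In Section~\ref{sec:merge} we reduce the merging of two clusters to min-plus products, by a recursion that leaves out one crossing at a time. Also, a single entry of a product may have many nearly optimal candidates, too many to inspect after every update. In Section~\ref{sec:product} we divide the candidates into three kinds and search each kind with a different structure.

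Several ingredients are borrowed. Bounding the number of created objects by the number of destroyed ones is the argument of Demetrescu and Italiano~\cite{di}. Keeping a logarithmic number of decremental copies of a graph goes back to Bentley and Saxe~\cite{bs}, and to Thorup~\cite{thorup} for shortest paths. Distance vectors that agree up to a constant were exploited by Li and Parter~\cite{lp}. We use the dynamic envelopes of Overmars and van Leeuwen~\cite{ovl}, and our treatment of length decreases follows~\cite{dpw}.

\section{Cluster Partitions and Distance Tables}\label{sec:prelim}

By standard transformations, we assume that $G$ is embedded and connected, has bounded degree, and that every edge consists of two opposite arcs. An arc of length $\infty$ is called \emph{long}. We represent a length by four numbers, compared lexicographically: the number of long arcs, the sum of the finite lengths, and two sums of random integers. For this, every arc receives two fixed independent random integers from $[1,n^c]$, for a large constant $c$. The following properties hold with high probability in all the graphs that we consider.
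\begin{itemize}
\item[(U1)] Shortest paths are unique. This follows from the isolation lemma~\cite{mvv}, applied to the third coordinate.
\item[(U2)] If four shortest paths in one graph satisfy $|p_1|-|p_2|=|p_3|-|p_4|$, then their arc incidence vectors satisfy the same identity. This holds because the paths do not depend on the fourth coordinate.
\end{itemize}
Correct answers do not depend on the random choices, so an adaptive adversary learns nothing about them.

\subsection{Clusters}

A \emph{hole} of a plane graph is a closed disc whose interior is disjoint from the graph. The vertices on its boundary have degree one and are called \emph{terminals}. We use the usual recursive decomposition~\cite{fr,kms}, in a form where edges rather than vertices are cut. The construction is recalled in Appendix~\ref{app:clusters}.

\begin{lemma}\label{lem:clusters}
In $\Ot(n)$ time we can subdivide edges, add long edges, and build a binary hierarchy of clusters of depth $O(\log n)$ with the following properties.
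\begin{enumerate}
\item Every cluster is a connected plane graph with $O(1)$ holes. The leaves have constant size.
\item A cluster $P$ is the disjoint union of its two children and a set of \emph{links}. These are edges of length zero that join a terminal of one child to a terminal of the other. The links cross $O(1)$ simple curves running between the children, called \emph{seams}.
\item Some $O(n/r)$ \emph{top clusters}, together with links between them, form the whole graph. Each has $O(r)$ vertices and $O(\sqrt r\,)$ terminals. Let $k_P$ be the number of terminals of the children of $P$. Within a top cluster, $k_P=O(\sqrt r\,)$ and $\sum_P k_P^2=\Ot(r)$.
\end{enumerate}
\end{lemma}

The length of an original arc is placed on one of its fragments, which lies in a leaf cluster. Links are never updated.

We number the links of each seam consecutively. A \emph{run} is the set of link ends on one side of a seam whose numbers form a dyadic interval. In every graph below, the terminals split into $\Ot(1)$ runs, and each run lies consecutively on a hole.

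\subsection{Storing Tables}

For a run $T$ and a vertex $x$, the vector $(d(t,x))_{t\in T}$ is a \emph{column}, and the vertices of $T$ are its \emph{rows}. The \emph{table} of a graph for a set $Z$ of \emph{targets} consists of the columns for all its runs and all $x\in Z$.

A column is stored as its first entry and a persistent complete binary tree. Each node holds the difference between the first entries of its two children. Using a global dictionary, we give each node a \emph{name}, determined by this difference and the names of its children. Two nodes of the same height have the same name exactly when their vectors differ by a constant. In $\Ot(1)$ time we can read an entry, add a constant to a column, or replace an interval of a column by the same interval of another one.

We also need topological information. Let $T$ be a set of terminals on a hole, and let $x$ be a terminal. The shortest paths from $T$ to $x$ form a tree. Two cyclically consecutive vertices of $T$ form a \emph{gap}. Their paths and the arc of the hole between them bound the \emph{region} of the gap. Every other hole lies in the region of exactly one gap. The left-to-right order of the leaves of the tree is the cyclic order of $T$, cut at one gap, which we call the \emph{wrap gap}. It is the gap whose region contains the hole of $x$. If $x$ lies on the hole of $T$, it is the gap at the position of $x$. If $x\in T$, we treat its trivial row separately.

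Consider the closed curve formed by the paths from $t,t'\in T$ and the arc of the hole from $t$ to $t'$. It encloses another hole exactly when it has nonzero algebraic crossing number with a curve joining the two holes. Crossing numbers add up along paths, so we store them with the lengths, as follows.

For every cluster, fix curves from a base point to each hole and to the start of each seam. In Section~\ref{sec:merge}, intervals of absent links will form further holes, which we reach by continuing along the seam. Every stored length or difference carries the crossing numbers with the fixed curves of its cluster and of all ancestors. It also carries, for every maximal interval of present links on the seams of its cluster, the signed number of links used. These are $O(\log n)$ integers, and they play no role in names. Tree nodes are passed only from a graph to its supergraphs. An interval of present links then stays on one side of every hole on its seam, so the stored numbers remain sufficient. Binary search now gives the following.

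\begin{lemma}\label{lem:gap}
The gap whose region contains a given hole, and in particular the wrap gap, can be found by reading $O(\log n)$ entries of the columns of $x$.
\end{lemma}

\subsection{Consequences of Planarity}

The next two lemmas are proved in Appendix~\ref{app:planar}.

\begin{lemma}\label{lem:two}
Let $T$ be a run of $H$, let $u,v$ be vertices, and let $f(t)=d_H(t,u)-d_H(t,v)$. Every sublevel set of $f$ is a cyclic interval of $T$. The same holds if $v$ lies on another hole and the distance to $v$ is measured after adding edges inside that hole. Consequently:
\begin{enumerate}
\item[(a)] the rows whose shortest path to $x$ uses a given arc form a cyclic interval;
\item[(b)] given the two columns, a sublevel set of $f$ can be found in $\Ot(1)$ time;
\item[(c)] given $s$ columns that are pairwise related in this way, each shifted by a constant, their lower envelope has $O(s)$ pieces and can be computed in $\Ot(s)$ time.
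\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:annulus}
Let $Y$ and $X$ be sets of terminals, each lying on one hole. Let $m=|Y|+|X|$, and let $B$ be the matrix of distances from $Y$ to $X$.
\begin{enumerate}
\item[(a)] In $\Ot(m)$ time, $B$ can be partitioned into Monge rectangles so that each row and each column meets $O(\log m)$ of them.
\item[(b)] Suppose that the two holes are different. Cut $B$ by a grid into squares of side $s\le m$, and let $e$ be an arc. Then only $O(m/s)$ squares contain both an entry whose path uses $e$ and an entry whose path does not.
\end{enumerate}
\end{lemma}

Part (a) lets us use standard algorithms for Monge matrices.

\begin{corollary}\label{cor:monge}
After $\Ot(m)$ preprocessing of $B$, we can create any number of initially empty sets of weighted rows. Each set supports the following operations in $\Ot(1)$ time: insert a row $y$ with weight $w_y$; delete a row; given $x$ and an interval of rows, find the member $y$ of that interval that minimizes $w_y+B[y,x]$. Moreover, Dijkstra's algorithm on a union of tables and links with $K$ terminals in total can be run in $\Ot(K)$ time.
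\end{corollary}
\begin{proof}
For each rectangle, keep a binary tree over its rows, as in~\cite{ovl}. Each node stores the column at which the best member moves from its left child to its right child. A query descends the tree. An update recomputes $O(\log m)$ of these columns by binary search. The last claim is the algorithm of~\cite{fr}, with the range minimum structure of~\cite{kmns}.
\end{proof}

\section{Merging Two Clusters}\label{sec:merge}

Fix a cluster $P$ and let $k=k_P$. We pass from the tables of its children to the table of $P$ by adding links. The first link joins two disjoint connected graphs, so each new column is a column of a child plus a constant. The other links are added in blocks. Let $b=2^{\lceil\sqrt{\log n}\,\rceil}$. A \emph{block} is a dyadic interval of links of one seam whose size is a power of $b$.

Let $H$ be an intermediate graph, and let $Y$ be the block to be added next. The ends of all absent links are terminals of $H$. We draw a thin disc around the part of the seam that carries $Y$, and one around every maximal interval of the other absent links. These discs are holes of $H$. Let $H'=H+Y$. The ends of the links of $Y$ are called \emph{sites}, and we denote their set by $Y$ as well. They form two runs.

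Let $T$ and $X$ be runs of $H'$. For $t\in T$, $y\in Y$ and $x\in X$, put
\[
D[t,x]=d_H(t,x),\qquad V[t,y]=d_{H'}(t,y),\qquad B[y,x]=d_H(y,x).
\]
Splitting a shortest path after its last link from $Y$ gives
\begin{equation}\label{eq:product}
d_{H'}(t,x)=\min\Bigl\{D[t,x],\ \min_{y\in Y}\bigl(V[t,y]+B[y,x]\bigr)\Bigr\}.
\end{equation}
By (U1), exactly one term attains the minimum. We let $\ell(t,x)$ be the corresponding site, or $t$ itself if the term is $D[t,x]$. The computation of~\eqref{eq:product} for all $t\in T$ and $x\in X$ is called a \emph{product}, and its \emph{size} is $m=|Y|+|X|$. Note that the size does not count the rows.

The matrices $D$ and $B$ are parts of the table of $H$, but $V$ refers to $H'$. We obtain it from two mutually recursive procedures.

\medskip\noindent
\textsc{Add}$(H,Y,Z)$ receives the table of $H$ for the targets $Z\cup Y$ and returns the table of $H+Y$ for $Z$. It calls \textsc{Inner}$(H,Y)$ to get $V$. Then it performs one product for every run $T$ of $H+Y$ and every run $X$ of $Z$.

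\medskip\noindent
\textsc{Inner}$(H,Y)$ receives a dyadic interval $Y$ of absent links and the table of $H$ for their ends. It returns the columns of these ends in $H+Y$.
\begin{itemize}
\item If $Y$ is a single link, each of the two columns is the minimum of two shifted columns of $H$, and Lemma~\ref{lem:two} applies.
\item Otherwise, split $Y$ into halves $Y_1$ and $Y_2$. Starting from $H$, add $Y_2$ by consecutive calls to \textsc{Add}, using the largest blocks that fit. The targets of these calls are the ends of the links of $Y$ that are still absent. Then call \textsc{Inner}$(H+Y_2,Y_1)$. Finally, start from $H$ again and do the same with the halves exchanged.
\end{itemize}

To compute the table of $P$, we split the remaining links into $O(b\log k)$ blocks and call \textsc{Add} on them in order, keeping all terminals as targets. The resulting sequence of steps does not depend on the lengths. We call it the \emph{circuit} of $P$. In each of its graphs the absent links form $O(\log n)$ intervals, as assumed in Section~\ref{sec:prelim}.

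\begin{lemma}\label{lem:circuit}
The products in the circuit of $P$ have total size $kn^{o(1)}$, and all other steps take $kn^{o(1)}$ time. The circuit can be evaluated in $k^2n^{o(1)}$ time.
\end{lemma}
\begin{proof}
Let $\Lambda(s)$ be the total size for a call of \textsc{Inner} on a block of $s$ links. On each of the first $\log b$ levels of halving, $b$ blocks of size $s/b$ are added. Each has $O(s)$ targets and makes its own call to \textsc{Inner}. These levels end in $b$ further calls on blocks of size $s/b$. Hence
\[
\Lambda(s)\le b(1+\log b)\,\Lambda(s/b)+\Ot(bs).
\]
The recurrence has depth $O(\sqrt{\log n}\,)$, so $\Lambda(s)=sn^{o(1)}$. The same recurrence counts the other steps. By Corollary~\ref{cor:monge}, one row of a product takes $\Ot(m)$ time, and there are at most $k$ rows.
\end{proof}

The circuit also tells us which entries a given arc affects.

\begin{lemma}\label{lem:probe}
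Suppose that the circuits of all clusters in a top cluster have been evaluated, and let $e=(u,v)$ be an arc. In $\sqrt r\,n^{o(1)}$ time we can find, for every product in a cluster containing $e$ and every target $x$, the cyclic interval of rows whose shortest path to $x$ uses $e$.
\end{lemma}
\begin{proof}
Go through these circuits bottom-up, with $u$ as an extra target and $v$ as an extra row. In a product, the column of $u$ is the lower envelope of $d_H(\cdot,u)$ and the columns $V[\cdot,y]+d_H(y,u)$. It takes $\Ot(m)$ time by Lemma~\ref{lem:two}(c). The row of $v$ takes $\Ot(m)$ time by Corollary~\ref{cor:monge}. The other steps are immediate. The path from $t$ to $x$ uses $e$ exactly when $d_{H'}(t,u)+|e|+d_{H'}(v,x)\le d_{H'}(t,x)$. These rows are found by Lemma~\ref{lem:two}(b).
\end{proof}

\section{Maintaining Products}\label{sec:product}

In this section we fix a top cluster and count only the updates inside it. Let $\tau=\lceil r^{1/4}\rceil$ and $J=\lceil\log\tau\rceil$. For $0\le j\le J$, divide the updates into \emph{$j$-epochs} of $\tau2^j$ consecutive updates. The graph $G_j$ has the lengths from the start of the current $j$-epoch, except that every arc updated since then is long. Thus $G_0\le G_1\le\dots\le G_J$ arc by arc. During a $j$-epoch, the only change to $G_j$ is that an arc becomes long. We call this a \emph{deletion}. It increases the distances whose paths used the arc, and leaves all other shortest paths as they were.

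We maintain all circuits for every \emph{level} $j$. At the start of a $j$-epoch, level $j$ is evaluated from scratch. After a deletion of $e$, we go through the circuits of the clusters containing $e$ bottom-up, advancing all levels together. Lemma~\ref{lem:probe} is applied beforehand, and steps other than products are simply repeated. It remains to describe how one product is updated at one level $j$. We write $B_i$ for its matrix $B$ at level $i$, and omit the index when $i=j$.

Let $\sigma$ be a power of two with $\sigma=\Theta(\sqrt k\,)$. Divide $T$ into $O(\sigma)$ dyadic \emph{groups} of at most $\sigma$ rows. The part of a column in a group is a \emph{chunk}. We may spend $\Ot(m\sigma)$ time on each deletion. This is enough to look at every chunk of the input and the output, but not at their entries.

\subsection{Finding Candidates}\label{sec:cand}

\paragraph{Classes.}
For each group $I$, partition the sites into \emph{classes} according to the name of their chunk of $V$. A class is \emph{large}\/ if it has at least $m/\sigma$ sites, so a group has at most $\sigma$ large classes. Within a class, the site minimizing $V[t,y]+B[y,x]$ is the same for all $t\in I$. For a large class, we call this site a \emph{leader} of $(I,x)$. After every deletion we build, from scratch, one set of Corollary~\ref{cor:monge} for each large class. This takes $\Ot(m\sigma)$ time in total.The remaining sites are handled through \emph{registration}. After a deletion, we unregister every pair $(I,y)$ whose chunk of $V$ has changed. We then register every unregistered pair whose class is not large. A pair stays registered until its chunk changes, even if its class becomes large.

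\paragraph{Snapshots.}
For every level $i$ we keep a \emph{snapshot} $S_i$, an earlier version of $B_i$. For every $i\ge j$ and every row $t$, we keep a set of Corollary~\ref{cor:monge} over the matrix $S_i$. It contains the sites registered for the group of $t$, with weights $V[t,y]$. Registering or unregistering a pair takes $\Ot(\sigma)$ time.

A \emph{refresh} sets $S_i=B_i$ for all $i$ and rebuilds these sets at all levels, in $\Ot(km)$ time. All products are refreshed at the start of every $0$-epoch.

\paragraph{Squares.}
After every deletion, we compare $B$ with the snapshots by a quadtree search. We start from a grid of squares whose side is the number of links in $Y$, and consider dyadic squares $Y'\times X'$ top-down. A square is
\begin{itemize}
\item \emph{matched}, if $B=S_i$ on it for some $i\ge j$;
\item \emph{flat}, if its columns in $B$ all have the same name;
\item \emph{split} into its quarters, if it is neither.
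\end{itemize}
Squares are truncated if $X$ is too short, and a square of side one is always flat. By comparing names, a square of side $s$ is classified in $\Ot(s)$ time. If the sides of the split squares add up to more than $m\sigma$, we abandon the search and \emph{force} a refresh, after which the initial squares are matched. So the sides of the final squares add up to $O(m\sigma)$.

For each unmatched flat square $Y'\times X'$, we pick $x_0\in X'$ and compute the lower envelope of the columns $V[\cdot,y]+B[y,x_0]$, for $y\in Y'$. This envelope gives the best site of $Y'$ for every row and every $x\in X'$. By Lemma~\ref{lem:two}(c), all these envelopes take $\Ot(m\sigma)$ time.

The final squares that contain a target $x$ partition the sites into intervals, the \emph{items} of $x$. Their number $\iota(x)$ satisfies $\sum_x\iota(x)=O(m\sigma)$. An item can be \emph{queried} for a row $t$ in $\Ot(1)$ time. If its square is matched, the query returns the best registered site of the item, using the set of $t$ over the matching snapshot. Otherwise it reads the envelope.

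\begin{lemma}\label{lem:cand}
Let $t\in I$, and suppose that $y=\ell(t,x)$ is a site. Then $y$ is a leader of $(I,x)$, or it is returned by the query to the item containing it.
\end{lemma}
\begin{proof}
The site $y$ is the unique minimizer in~\eqref{eq:product}. So it is the leader of its class, if that class is large. Otherwise $(I,y)$ is registered. The query then minimizes the current values $V[t,y']+B[y',x]$ over a set that contains $y$.
\end{proof}

In particular, any single entry of the product can be computed in $\Ot(\iota(x)+\sigma)$ time.

\subsection{Building the Columns}\label{sec:build}

Fix a target $x$. The shortest paths in $H$ from $T\cup Y$ to $x$ form a tree with leaves $T\cup Y$. In the cyclic order of these leaves, $T$ and $Y$ do not interleave, since they lie on disjoint discs. The sites appear in the gap of $T$ whose region contains the hole of $Y$, and vice versa. So Lemma~\ref{lem:gap}, applied to $D$ and $B$, determines this cyclic order.

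Next consider the tree of shortest paths from $T$ to $x$ in $H'$. We find its wrap gap by Lemma~\ref{lem:gap}, computing $O(\log n)$ single entries. The wrap gap cuts $T$ into at most two intervals. Let $t_1<t_2$ lie in the same interval. Their \emph{window} is the cyclic interval of $T\cup Y$ from $\ell(t_1,x)$ to $\ell(t_2,x)$. It is a single element if the two are equal.

\begin{lemma}\label{lem:window}
On each of the two intervals, $\ell(t,x)$ moves from left to right through the leaves of the tree in $H$. In particular, for $t_1\le t\le t_2$ it lies in the window of $t_1$ and $t_2$.
\end{lemma}
\begin{proof}
On such an interval, the paths in $H'$ are ordered from left to right. Each ends with the path in $H$ from $\ell(t,x)$ to $x$. Suppose that $\ell(t,x)\ne\ell(t',x)$. Both are leaves in $H$, so the two paths merge on these final parts. Their order in the tree of $H'$ is therefore the order of $\ell(t,x)$ and $\ell(t',x)$ in the tree of $H$.
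\end{proof}

This lets us compute a chunk by \emph{bisection}. We first find the leaders. Then we compute the middle row from $D$ and from the leaders and items that meet the window, and we recurse on both halves. Windows at the same depth share only endpoints. So the cost is $\Ot(\sigma)$, plus $\Ot(1)$ for each item that meets the window of the chunk.

We now assemble the output. The first and last row of each group are computed for all targets directly, in $\Ot(m\sigma)$ time in total. This gives a window for every pair $(I,x)$ that is not cut by the wrap gap. There are four cases.
\begin{enumerate}
\item The window is a single site $y$. We copy the chunk of $V[\cdot,y]$ and add $B[y,x]$.
\item The window contains no site. We copy the chunk of $D[\cdot,x]$.
\item The group is cut by the wrap gap, or its window contains both a site and a row. By Lemma~\ref{lem:window}, this happens for $O(1)$ groups per target. We use bisection, separately on each side of the wrap gap.
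\item The window $W$ consists of two or more sites. We call the pair \emph{regular}. Its \emph{key} consists of $I$, $W$, and the vector $B[W,x]$ up to an additive constant, which is described by $O(\log n)$ names and differences. If no path of the pair used the deleted arc, we keep the old chunk. Then we go through the other regular pairs. If a pair with the same key already has a current chunk, we copy that chunk and shift it. Otherwise we use bisection, and we say that the pair is \emph{computed}.
\end{enumerate}
The copy in the last case is correct because the chunk equals $\min_{y\in W}(V[\cdot,y]+B[y,x])$. By (U2), its crossing numbers are correct too. Finally, the chunks of each target are joined into a column.

For a fixed target, the windows of different groups on one side of the wrap gap share only endpoints. So all bisections for $x$ spend $\Ot(\iota(x)+\sigma)$ time on items. We have shown the following.

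\begin{lemma}\label{lem:step}
A deletion takes $\Ot(m\sigma)$ time in one product at one level. In addition, it takes $\Ot(\sigma)$ time for each pair that is registered, unregistered or computed, and $\Ot(km)$ time for a forced refresh.
\end{lemma}

\subsection{Amortized Analysis}

We bound the three additional costs in turn. In this subsection, only updates inside the cluster $P$ of the product are counted.

\begin{lemma}\label{lem:reg}
During a $j$-epoch with $u$ updates, $O(m\sigma+um)$ pairs are registered or unregistered at level $j$.
\end{lemma}
\begin{proof}
At most $O(m\sigma)$ pairs are registered at any time. So it suffices to show that deleting an arc $e$ unregisters $O(m)$ pairs. By Lemma~\ref{lem:two}(a), each site has at most two groups in which some, but not all, paths use $e$.

Now fix $I$, and consider the registered pairs $(I,y)$ in which all paths use $e$. Their chunks equal the chunk of the tail of $e$, up to a constant. When the last of them was registered, all of them already had their present chunks. So they belonged to one class, which was not large. Hence there are fewer than $m/\sigma$ of them, in each of $O(\sigma)$ groups.
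\end{proof}

\begin{lemma}\label{lem:comp}
During a $j$-epoch with $u$ updates, $O(m\sigma+um)$ pairs are computed at level $j$.
\end{lemma}
\begin{proof}
Give a token to a pair when it is computed, and remove the token when its chunk changes. A pair holds at most one token. So it suffices to show that deleting $e$ removes $O(m)$ tokens. As before, there are $O(m)$ pairs in which some, but not all, paths use $e$.

Consider a pair $(I,x)$ that holds a token and in which all paths use $e$. Whether a pair is regular depends only on its paths. Indeed, these determine whether the wrap gap cuts $I$, and they bound the region that would have to contain the hole of $T$ for the window to contain a row. So the pair has been regular ever since it received the token.

Its first and last paths have different last sites, but they coincide from $e$ onwards. So both sites precede $e$. They are the last sites on the paths from these two rows to the tail of $e$, and they do not depend on $x$. By Lemma~\ref{lem:two}(a), the rows whose path to the tail of $e$ has a given last site form a cyclic interval. Hence only $O(m)$ groups $I$ can occur.

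Finally, each group occurs for at most one target. Suppose that $(I,x)$ and $(I,x')$ both qualify, and that $(I,x')$ was computed later. At that moment both pairs had their present paths, and therefore the same window $W$. The paths from the two ends of $W$ merge at a vertex $z$, at or before the tail of $e$, and $z$ is the same for $x$ and $x'$. All sites of $W$ lie between these two ends in the left-to-right order, so their paths in $H$ to $x$ and to $x'$ pass through $z$. Thus the two keys were equal, and the chunk of $(I,x')$ would have been copied rather than computed.
\end{proof}

The last bound is the reason for keeping several levels. A recently shortened arc may hide all the structure of $B$, and its deletion reveals that structure again. The revealed part must then be found in the snapshot of an older level.

\begin{lemma}\label{lem:refresh}
Over $u$ updates that fall into $z$ different $J$-epochs, the forced refreshes of a product take $\Ot(\sigma(zm^2+um))$ time.
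\end{lemma}
\begin{proof}
Say that a square is \emph{mixed}\/ for an arc at level $i$ if some, but not all, of its paths in $B_i$ use that arc. If all its paths use the arc, the square is flat. By Lemma~\ref{lem:annulus}(b), the sides of the dyadic squares that are mixed for one arc add up to $\Ot(m)$.

When level $j$ forces a refresh, consider each square that was split. Let $i\ge j$ be the largest level with $B_i=B_j$ on this square, and put a \emph{mark} on the square at level $i$. The weight of the mark is the side of the square. We remove the mark when $B_i$ changes on the square, or when the $i$-epoch ends. The square was not matched, so $B_i$ has changed on it since the previous refresh. Hence it had no mark at level $i$. A forced refresh thus creates marks of weight at least $m\sigma$, and it costs $\Ot(km)=\Ot(\sigma)\cdot m\sigma$. It remains to show that the total weight of all marks is $\Ot(zm^2+um)$.

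A marked square is not flat in $B_i$. So if a deletion removes its mark, the square is mixed for the deleted arc. This accounts for weight $\Ot(um)$.

At the end of a $J$-epoch, the marks of level $J$ have weight at most $\sum_s s\cdot O((m/s)^2)=O(m^2)$, where $s$ ranges over the powers of two.

Now let $i<J$, and consider a mark that is present at the end of an $i$-epoch. When it was created, $B_i\ne B_{i+1}$ on its square. Since then, $B_i$ has not changed there, and $B_{i+1}\ge B_i$ has only increased. So some path of the square uses an arc $f$ that is shorter in $G_i$ than in $G_{i+1}$, and the square is mixed for $f$. Such an arc was updated during the preceding $i$-epoch. Every update is charged in this way once per level, for weight $\Ot(m)$.
\end{proof}

\begin{theorem}\label{thm:dec}
The tables of all clusters of a top cluster in the graph $G_0$ can be maintained over $u$ updates in $(r^{5/4}+ur^{3/4})\,n^{o(1)}$ total time.
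\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:clusters} and~\ref{lem:circuit}, the sum of $km$ over all products in the top cluster is $rn^{o(1)}$, and so is the sum of $m^2$. The first sum pays for evaluating a level from scratch and for a scheduled refresh. It also pays for the terms $m\sigma$ in Lemmas~\ref{lem:reg} and~\ref{lem:comp}, which are multiplied by $\Ot(\sigma)$. These costs arise at most once per $\tau$ updates on each level.

An update lies in $O(\log n)$ clusters. For each of them, Lemmas~\ref{lem:step}--\ref{lem:refresh} charge it $\Ot(m\sigma)$ per product, which is $k^{3/2}n^{o(1)}\le r^{3/4}n^{o(1)}$ in total. Finally, the terms $\sigma m^2$ add up to $r^{5/4}n^{o(1)}$ per $J$-epoch, and a $J$-epoch has at least $\sqrt r$ updates.
\end{proof}

\section{Dynamic Shortest Paths and Maximum Flows}

In each top cluster, the current graph is obtained from $G_0$ by decreasing fewer than $\tau$ lengths. Decreases are much easier to handle than increases.

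\begin{lemma}\label{lem:decrease}
Given the tables of all clusters of a top cluster, we can decrease the length of an arc in $\Ot(\sqrt r\,)$ time, leaving the old tables intact.
\end{lemma}
\begin{proof}
Let the arc be $(u,v)$, with new length $w$. Go through the clusters $P$ containing it, bottom-up. Using Corollary~\ref{cor:monge} on the tables of the children of $P$, compute the distances in $P$ from its terminals to $u$, and from $v$ to its terminals. Both searches start from the corresponding distances in the child containing the arc. Store $d_P(\cdot,u)$ as a column for each run. The new column of a terminal $x$ is
\[
\min\{d_P(\cdot,x),\ d_P(\cdot,u)+w+d_P(v,x)\}.
\]
By Lemma~\ref{lem:two}(b), it arises from the old column by replacing at most two intervals. This takes $\Ot(1)$ time per column.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:dec} to each of the $O(n/r)$ top clusters. The terms $r^{5/4}$ give the preprocessing bound. After an update in a top cluster, we start from its tables in $G_0$ and apply Lemma~\ref{lem:decrease} to each arc updated in the current $0$-epoch. This takes $\Ot(\tau\sqrt r\,)=\Ot(r^{3/4})$ time and gives the tables of the current graph.

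To find the distance from $s$ to $t$, take all top clusters. As long as one of the chosen clusters contains $s$ or $t$ and is not a leaf, replace it by its children and its links. We end with at most two explicit leaves, and with tables and links on $\Ot(n/\sqrt r\,)$ terminals. Their union preserves the distance from $s$ to $t$, and Corollary~\ref{cor:monge} computes it.
\end{proof}

\begin{corollary}\label{cor:flow}
Let $G$ be a connected plane directed graph with nonnegative real capacities. After $n^{6/5+o(1)}$ preprocessing time, each of the following takes $n^{3/5+o(1)}$ amortized time: changing a capacity, and reporting the value of a maximum $s$-$t$ flow for given vertices $s,t$ on a given common face.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} to the dual graph, with capacities as lengths. Expand each dual vertex into a cycle of zero-length edges, one for each corner of its face. For a query, make the edges of a corner at $s$ and of a corner at $t$ long. This splits the cycle of the common face into two paths. By Hassin's theorem~\cite{hassin}, the flow value is the distance from one path to the other. We ask for this distance and restore the two edges.
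\end{proof}

\appendix

\section{Construction of Clusters: Proof of Lemma~\ref{lem:clusters}}\label{app:clusters}

To split a cluster of size $s$, contract each hole to a vertex and triangulate. Take a balanced simple cycle separator with $O(\sqrt s\,)$ vertices~\cite{miller}. As in~\cite{kms}, we balance vertices, terminals and holes in turn.

Push the cycle off the edges and off the ordinary vertices, which have bounded degree. This gives a simple closed curve that crosses $O(\sqrt s\,)$ edges and passes through each hole at most once. Its parts outside the holes are the seams. If it meets no hole, we open it at an arbitrary point. At each crossing we subdivide the edge twice and make the middle part a link. Each side has one new hole, together with the old holes strictly inside it.

Along both sides of each seam we add a path of long edges, through new vertices on the cut edges. This keeps every hole surrounded by a cycle of long edges, so both children are connected. Only $O(\sqrt s\,)$ vertices and edges are added.

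The recurrences for sizes, terminals and holes are therefore those of~\cite{kms}. Their analysis gives depth $O(\log n)$ and $O(1)$ holes per cluster. It also shows that there are $O(n/r)$ maximal clusters with at most $r$ vertices and $O(\sqrt r\,)$ terminals. These are the top clusters. Below them, sizes decrease geometrically, so all terminal counts remain $O(\sqrt r\,)$.

For the sum of squares, let a cluster of size $s$ have $p$ terminals, and let its children have $p_1$ and $p_2$. Then $p_1+p_2\le p+O(\sqrt s\,)$, so $p_1^2+p_2^2\le 1.01p^2+O(s)$. At every third depth we also have $\max\{p_1,p_2\}\le\frac34p+O(\sqrt s\,)$, so $p_1^2+p_2^2\le0.8p^2+O(s)$. The sizes at each depth add up to $O(r)$. Hence so do the squared terminal counts. \qed

\section{Consequences of Planarity: Proofs of Lemmas~\ref{lem:two} and~\ref{lem:annulus}}\label{app:planar}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
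Suppose that $t_1,t_2,t_3,t_4$ are in cyclic order, and that $f(t_1)$ and $f(t_3)$ are both smaller than $f(t_2)$ and $f(t_4)$. The paths from $t_1$ and $t_3$ to $u$, together with the hole, separate $t_2$ from $t_4$. So the path to $v$ from one of the latter two meets one of these paths. Say that the path from $t_2$ meets the path from $t_1$. If edges were added inside the hole of $v$, we take the row that is separated from that hole, so that the meeting occurs before any added edge. Exchanging the paths at the meeting point gives $f(t_2)\le f(t_1)$, a contradiction.

For (a), the rows using an arc $(u,v)$ form a sublevel set of $d(\cdot,u)-d(\cdot,x)$.

For (b), note that $f$ is cyclically unimodal. By comparing names, we can find in $\Ot(1)$ time the next change of $f$ after any given row. Suppose that the first change is an increase; the other case is symmetric. The rows before the first maximum of $f$ are exactly those whose value is at least that of the first row and whose next change is an increase. So binary search finds the maximum. A second search finds the end of the subsequent descent. This splits $T$ into three monotone parts, each of which can be searched.

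For (c), any two of the columns cross at most twice. So an envelope of $s$ of them has at most $2s-1$ pieces. We compute it by divide and conquer, using (b) to merge.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:annulus}]
If the two holes coincide, (a) is the usual partition by repeated halving~\cite{fr}. Otherwise, remove both holes from the sphere. The universal cover of the remaining annulus is a strip. The lifts of $Y$ lie on one side and those of $X$ on the other, and we number both by the integers from left to right. Call a pair $(\tilde y,\tilde x)$ \emph{tight} if the shortest path from $y$ to $x$ has a lift from $\tilde y$ to $\tilde x$. Every entry of $B$ corresponds to one tight pair, up to translation.

The tree of shortest paths into a vertex lifts to a tree that is disjoint from its translates. So its leaves are $|Y|$ consecutive lifts. In particular, the rows tight with $\tilde x$ form an interval of length $|Y|$, and crossing numbers let us find it by binary search.

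This interval moves weakly to the right as $\tilde x$ increases. Otherwise there are $\tilde x<\tilde x'$ and $\tilde y<\tilde y'$ such that $\tilde y'$ is a translate of $\tilde y$, and both $(\tilde y,\tilde x')$ and $(\tilde y',\tilde x)$ are tight. Their paths cross. Exchanging them gives walks from $y$ to $x$ and from $y$ to $x'$ of the same total length, but with different lifts. This contradicts (U1). Thus the tight pairs form a band between two monotone staircases. By the same exchange argument, every rectangle inside the band is Monge.

For (a), take one period of columns and halve it recursively. For each interval of columns, take the rows that are tight with all of it, but not with all of its parent interval. These rows form at most two intervals, and so at most two rectangles. Each row is tight with an interval of columns, so it is used $O(1)$ times per depth.

For (b), draw opposite arcs separately and fix a lift $\tilde e$ of $e$. Each entry whose path uses $e$ corresponds to exactly one tight pair whose lifted path uses $\tilde e$. By the tree argument above, applied at the tail and at the head of $\tilde e$, all these pairs lie in one $|Y|\times|X|$ rectangle $Q$. We identify $Q$ with a cyclic shift of $B$.

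Let $(\tilde y,\tilde x)$ and $(\tilde y',\tilde x')$ be tight, with $\tilde y\le\tilde y'$ and $\tilde x\le\tilde x'$. Then the first path is nowhere strictly to the right of the second. Otherwise the left and right boundaries of their union would be different paths with the same ends and no larger total length, contradicting (U1). So a monotone staircase separates the tight pairs that pass strictly to the left of $\tilde e$ from all other tight pairs. Another staircase does the same on the right.

Hence the entries that use $e$ form the part of $Q$ cut out by four monotone staircases. A square containing entries of both kinds meets one of these staircases or the border of $Q$. Each of these curves meets $O(m/s)$ squares.
\end{proof}

\end{document}
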